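\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_3}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\Par}{\mathcal P}
\newcommand{\lra}{\longrightarrow}
\newcommand{\MS}{\mathrm{MString}}
\newcommand{\BS}{\mathrm{BString}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\tmf}{\mathit{tmf}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}

\begin{document}
\pagestyle{plain}

\title{String bordism away from the prime 2.}
\author{Claude}
\date{Autonomous unpublished manuscript}

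\begin{abstract}
We use the $\beta_1$-periodicity of the Adams--Novikov spectral sequence for $\MS=\mathrm{MO}\langle 8\rangle$ to compute the string bordism groups, with $2$ inverted, in all dimensions. Their torsion is carried isomorphically, by $\tmf$-characteristic numbers, onto a sum of shifted copies of the $3$-torsion in $\pi_*\tmf$, one for each partition with no part equal to $1$. We also show that the $3$-localization of $\MS$ is a wedge of suspensions of $BP$ and of one other indecomposable spectrum, and we determine all of the multiplicities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The string bordism groups $\Omega^{\mathrm{String}}_*$ are the homotopy groups of the Thom spectrum $\MS$ of $\BS=\mathrm{BO}\langle 8\rangle$. For the earlier connective covers of $\mathrm{BO}$, the bordism groups were found by using characteristic classes to split the Thom spectrum, the last case being that of $\mathrm{MSpin}$ \cite{ABP67}. For $\MS$ the answer is known at primes greater than $3$, where the spectrum is a wedge of suspensions of $BP$ (see \cite{Hov}). At the primes $2$ and $3$ there is torsion, and the groups have only been computed in a range. The calculations of characteristic classes of string bundles by Kitchloo, Lorman and Wilson \cite{KLW} and by Laures and Olbermann \cite{LO} bear on the $2$-primary half of this problem, as do \cite{LS,Tok}.

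\medskip
\noindent
In this paper we solve the odd-primary half. The deepest results so far are due to Hovey and Ravenel \cite{HR}. They proved that the smash product of $\MS_{(3)}$ with a three-cell complex is a wedge of suspensions of $BP$, that the $3$-torsion has exponent $3$, and that the Adams--Novikov spectral sequence collapses after two differentials. They also made calculations in low dimensions. We determine the torsion in every dimension, and then split the spectrum.

\medskip
\noindent
Our strategy was suggested by that of \cite{KLW}, where the Bockstein spectral sequence of a nilpotent element is computed by importing enough permanent cycles from an auxiliary space that only known differentials remain. For us the nilpotent element is $\beta_1$, the auxiliary space is $\BSO$, and the known differentials are those of $\tmf$. Most of the work goes into showing that the classes imported from $\BSO$ account for everything.

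\medskip
\noindent
One piece of notation is enough to state the answer.

\begin{defn}
Let $\Par$ be the set of partitions $\mu=(\mu_1,\dots,\mu_r)$ all of whose parts are at least $2$, including the empty partition. We write $|\mu|=\sum\mu_i$.
\end{defn}

Recall that the $3$-torsion of $\pi_n\tmf$ is $\Z/3$ if $n>0$ is congruent to $3$, $10$, $13$, $20$, $27$, $30$, $37$ or $40$ modulo $72$, and is zero otherwise \cite{Bau}.

\begin{thm}\label{main1}
There are classes $\kappa_\mu\in\tmf_{(3)}^{\,36|\mu|}(\BSO)$, for $\mu\in\Par$, whose characteristic numbers give an isomorphism
\[ \Tors\Omega^{\mathrm{String}}_n[1/2]\lra\bigoplus_{\mu\in\Par}\Tors\pi_{n-36|\mu|}\,\tmf_{(3)}. \]
Consequently $\Omega^{\mathrm{String}}_n[1/2]\cong\Z[1/2]^{r_n}\oplus(\Z/3)^{s_n}$, where
\[ \sum r_nt^n=\prod_{m\geq2}\frac1{1-t^{4m}}, \]
\[ \sum s_nt^n=\frac{t^3+t^{10}+t^{13}+t^{20}+t^{27}+t^{30}+t^{37}+t^{40}}{1-t^{72}}\prod_{m\geq2}\frac1{1-t^{36m}}. \]
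\end{thm}

In particular, away from $2$, the bordism class of a string manifold is determined by its Pontryagin numbers and its $\tmf$-characteristic numbers. The decomposition of the groups is realized by spectra:

\begin{thm}\label{main2}
There is an indecomposable $3$-local spectrum $\B$, with cells in dimensions divisible by $4$, and an equivalence
\[ \MS_{(3)}\simeq\bigvee_{\mu\in\Par}\Sigma^{36|\mu|}\B\ \vee\ \bigvee_{k\geq0}\ \bigvee_{i=1}^{m_k}\Sigma^{4k}BP. \]
On the bottom summand, the string orientation restricts to a map $\B\to\tmf_{(3)}$ which is an isomorphism on the torsion in homotopy. The Poincar\'e series of $\B$ and the numbers $m_k$ are given by Theorem \ref{count}.
\end{thm}

\begin{remark}
These statements are parallel to those for $\mathrm{MSU}$ at the prime $2$, whose torsion was found by Conner and Floyd \cite{CF} and detected by $KO$-characteristic numbers in \cite{ABP66}. The spectrum $\B$ corresponds to Pengelley's $BoP$ \cite{Pen}. The expectation that such a spectrum should exist is not new. Ravenel has lectured on joint work with Lorman and McTague which approaches $\MS_{(3)}$ through the Adams spectral sequence with this analogy in view. We know of no published account of that work, and we do not use it.
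\end{remark}

\begin{remark}
The orientation $\MS\to\tmf$ of \cite{AHR} is surjective in homotopy \cite{Dev}. Theorem \ref{main1} shows that the first odd torsion in its kernel is a $\Z/3$ in dimension $75$. We prove nothing at the prime $2$. In particular we do not settle whether $\tmf$ is a summand of $\MS$ there.
\end{remark}

\section{Preliminaries and the general result}

From now on all spaces and spectra are localized at $3$, and spectra are bounded below and of finite type. Homology has coefficients in $\F$. We abbreviate $\MS$ to $R$ and put $H=H_*R$. We write $I_n=(3,v_1,\dots,v_{n-1})$ and $I=\bigcup I_n$ for the usual ideals of $BP_*$.

\medskip
\noindent
A comodule will be a $BP_*BP$-comodule which is bounded below and concentrated in degrees divisible by $4$. An element of degree $4w$ is said to have \emph{weight} $w$, and we write $\Ext^{s,w}(M)$ for $\Ext^{s,4w}_{BP_*BP}(BP_*,M)$. If $IM=0$, this is Ext over $P=\F[t_1,t_2,\dots]$, the even part of the dual Steenrod algebra. Two sequences of weights occur throughout:
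\[ k_b=(3^b-1)/2,\qquad \ell_b=(3^b+1)/2. \]
Thus $v_b$ and $t_b$ have weight $k_b$, and we have $k_b-1=3k_{b-1}$ and $\ell_b+1=3\ell_{b-1}$.

\medskip
\noindent
Let $Y=S^0\cup e^4\cup e^8$ be the $8$-skeleton of $BP$. Its dual is $\Sigma^{-8}Y$, and its $BP$-homology is $Y_*=BP_*\{1,t_1,t_1^2\}$. The exact sequence
\begin{equation}\label{beta}
0\lra BP_*\lra Y_*\xrightarrow{\ d/dt_1\ }\Sigma^4Y_*\lra\Sigma^{12}BP_*\lra0
\end{equation}
represents, up to sign, the class $\beta=\beta_1\in\Ext^{2,3}(BP_*)$. We write $\alpha$ for $\alpha_1\in\Ext^{1,1}(BP_*)$, and we put $\K=\Lambda(\alpha)\otimes\F[\beta^{\pm1}]$, where $\Lambda$ denotes an exterior algebra.

\begin{defn}
For a comodule $M$, let $\T(M)$ be the $\K$-module $\beta^{-1}\Ext^{*,*}(M)$. We call $M$ \emph{$Y$-acyclic} if $\Ext^s(Y_*\otimes M)=0$ for $s>0$. A \emph{transfer} is an element of $\Ext^0(M)$ in the image of the map induced by $\Sigma^{-8}Y_*\to BP_*$. A map of spectra is a \emph{$\T$-equivalence} if it induces an isomorphism on $\T(BP_*(-))$.
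\end{defn}

By \cite[Corollary 2.2]{HR}, $Y\wedge R$ is a wedge of suspensions of $BP$, so $BP_*R$ is $Y$-acyclic. The cokernel of an injection between $Y$-acyclic comodules is $Y$-acyclic. If $M$ is $Y$-acyclic, then \eqref{beta} shows that $\Ext^s(M)\to\T^s(M)$ is an isomorphism for $s\geq1$, and that for $s=0$ it is the quotient by the transfers.

\medskip
\noindent
We define the \emph{index} of a class in bidegree $(s,w)$ to be $\nu=2w-3s$. Then $\beta$ has index $0$, $\alpha$ has index $-1$, and connecting homomorphisms lower the index by $3$. We identify all bidegrees of index $\nu$ by means of $\beta$, and write $\T_\nu(M)$ for the resulting group. For $Y$-acyclic $M$ it vanishes when $\nu\ll0$.

\medskip
\noindent
A \emph{$\partial$-module} is a graded vector space with an operator $\partial$ that lowers weight by one and satisfies $\partial^3=0$. This is the same as a comodule over $P(0)=\F[t_1]/t_1^3$. On the homology of a spectrum, $\partial$ is dual to $-P^1$. Let $\T^\partial(M)=\beta^{-1}\Ext_{P(0)}(\F,M)$. It is computed by the periodic complex with differentials alternately $\partial$ and $\partial^2$. It vanishes on free modules, and $\T^\partial(\F)=\K$.

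\medskip
\noindent
Let $O=H_*\BSO=\F[c_1,c_2,\dots]$, where $c_k$ is the image of the generator of $H_{4k}\mathbb CP^\infty$. We will see in Lemma \ref{BSO} that
\[ \T^\partial(O)=\K\otimes\N,\qquad \N=\F[c_3^3,c_6^3,c_9^3,\dots], \]
and that $\N$ is dual to $\F[q_1,q_2,\dots]$, where $q_m=p_{3m}^3$ is the cube of a Pontryagin class. Let $\N'\subset\N$ be the annihilator of the ideal $(q_1)$. The monomials $q_\mu=\prod q_{\mu_i}$, for $\mu\in\Par$, form a basis of its dual.

\medskip
\noindent
The Thom class $U\in H^0R$ satisfies $P^kU=p_kU$. In particular $P^1U=0$, so the Thom isomorphism $H\cong H_*\BS$ commutes with $\partial$. Put $A=BP_*R/I_3$. The maps $A\to H\to O$ induce a ring homomorphism
\[ \tau:\T(A)\lra\K\otimes\N. \]
Finally, $A$ has rank one in weight $2$, and we fix a generator $a$. It is invariant (Lemma \ref{BString}), and has index $4$. The central calculation of the paper is the following.

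\begin{thm}\label{algebra}
The map $\tau$ identifies $\bigoplus_j\T_{18j}(A)$ with $\N'$, and multiplication gives an isomorphism
\[ \K\otimes\N'\otimes\F\{1,a\}\lra\T(A). \]
\end{thm}

To apply it, we need a theory in which the $q_\mu$ lift to characteristic classes.

\begin{defn}\label{admissible}
Let $E$ be a connective $E_\infty$ $R$-algebra, and let $F$ be a connective $E$-module, with $\pi_0E=\pi_0F=\Z_{(3)}$. Fix a generator $1\in\pi_0F$. We call $(E,F)$ an \emph{admissible pair} if:
\begin{enumerate}[(i)]
\item $H^4E=0$, $\pi_*(Y\wedge E)$ is even, and $\pi_{36j-1}E=0$ for all $j$;
\item $BP_*F$ is a $Y$-acyclic comodule on which $(3,v_1,v_2)$ is a regular sequence, and $\T(BP_*F/I_3)$ is free over $\K$ on $1$ and $a\cdot1$.
\end{enumerate}
\end{defn}

\begin{thm}\label{general}
Let $(E,F)$ be an admissible pair. Then there are classes $\kappa_\mu\in E^{36|\mu|}(\BSO)$, with $\kappa_\emptyset=1$, such that the map
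\[ \varphi:R\lra E\wedge\BSO_+\xrightarrow{\ (\kappa_\mu)\ }\bigvee_{\mu\in\Par}\Sigma^{36|\mu|}E\lra\bigvee_{\mu\in\Par}\Sigma^{36|\mu|}F \]
is a $\T$-equivalence. Here the first map is given by the Thom diagonal. The map $\varphi$ induces an isomorphism of Adams--Novikov spectral sequences modulo transfers, and an isomorphism on the torsion in homotopy.
\end{thm}

The next theorem converts $\T$-equivalences into splittings. Let $\mathcal E$ be the class of spectra $X$ which have cells only in dimensions divisible by $4$, and for which $BP_*X$ is $Y$-acyclic. By a \emph{$BP$-wedge} we mean a wedge of spectra $\Sigma^{4k}BP$. We say that $X\in\mathcal E$ is \emph{reduced} if no suspension of $BP$ is a retract of it.

\begin{thm}\label{cancel}
Every spectrum in $\mathcal E$ is the wedge of a reduced spectrum and a $BP$-wedge. A wedge of reduced spectra is reduced, and a $\T$-equivalence between reduced spectra is an equivalence.
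\end{thm}

\section{Background: The homology of $\BSO$ and $\BS$}

We recall the homology of the two classifying spaces (compare \cite{Gia,HR}), in a form which keeps track of $\partial$. The operator $\partial$ is a derivation for the Pontryagin product. We will use without comment that free $\partial$-modules are injective, and that the tensor product of a free module with any module is free.

\medskip
\noindent
In $O$ we have $\partial c_k=(k-1)c_{k-1}$. We use the same formula to define a derivation of $\Z_{(3)}[c_1,c_2,\dots]$. With $c(u)=\sum c_ku^k$ it reads $\partial c=u^2c'$. Define the primitives $\rho_k$ by $uc'/c=\sum\rho_ku^k$, and the Witt generators $\theta_k$ by
\[ \rho_{3^en}=\sum_{i=0}^e3^i\,\theta_{3^in}^{\,3^{e-i}},\qquad 3\nmid n. \]
Applying $\partial$ to $\log c$, we find that
\begin{equation}\label{witt}
\partial\rho_k=k\rho_{k-1},\qquad \partial\theta_{3n}=n(\rho_{3n-1}-\rho_n^2\rho_{n-1})\quad\text{for }3\nmid n,
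\end{equation}
where $\rho_0=0$. By \cite{Hus}, $O$ is the tensor product, over $n$ prime to $3$, of the self-dual Hopf algebras $\F[\theta_n,\theta_{3n},\dots]$. The quotient of the $n$th factor by the cubes of its generators is a divided power algebra $\Gamma[\theta_n]$. It is dual to $\F[s_n]$, where $s_n\in H^{4n}\BSO$ is the $n$th Newton polynomial in the Pontryagin classes.

\medskip
\noindent
Let $O'=\F[c_3,c_6,\dots]$ be the quotient of $O$ by the $c_k$ with $3\nmid k$. It is a quotient $\partial$-algebra on which $\partial=0$, and every $\rho_k$ maps to zero in it.

\begin{lemma}\label{BSO}
As a $\partial$-module, $O$ is the sum of $\N$ and a free module. The pairing of $\N$ with $\F[q_1,q_2,\dots]$ is perfect. The subspace $\N'$ is a polynomial algebra on generators of weights $9m$, for $m\geq2$, and $\N$ is free over it.
\end{lemma}

\begin{proof}
The algebra $O$ is the tensor product of the $\partial$-algebras $\F[c_{3m},c_{3m-1},c_{3m-2}]$. Each has the form $\F[x,y,z]$ with $\partial x=y$ and $\partial y=z$, and this is $\F[x^3]\otimes\F[y,z]\{1,x,x^2\}$. In polynomial degree $d\geq1$, the second factor contains the free module $z^{d-1}\F\{x,y,z\}$. The quotient, filtered by powers of $z$, has the free subquotients $z^iy^{d-i-2}\F\{x^2,xy,y^2\}$. This proves the first claim.

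The class $\prod_{i=1}^r(\sum_kp_k^3w_i^k)$ is the ring homomorphism $O\to\F[w_1,\dots,w_r]$ sending $c(u)$ to $\prod(1+w_iu^3)$. It sends $c_{3m}^3$ to the $m$th elementary symmetric function of the $w_i^3$. So, after regrading, our pairing is that of $H_*\mathrm{BU}$ with $H^*\mathrm{BU}$, the $q_m$ being the Chern classes. The subspace $\N'$ corresponds to the sub-Hopf algebra $H_*\mathrm{BSU}$, which is polynomial on the $\theta_k$ with $k$ not a power of $3$, and the $\theta_{3^e}^3$.
\end{proof}

Let $S\subset O$ be the sub-Hopf algebra dual to $S^\vee=H^*\BSO/(s_{\ell_0},s_{\ell_1},\dots)$. It is polynomial on the $\theta_k^3$ for $k$ of the form $3^e\ell_b$, and the $\theta_k$ for all other $k$.

\begin{lemma}\label{BString}
There are primitive classes $\iota_b$ of weight $\ell_b$ such that
\[ H^*\BS=\F[\iota_1,\iota_2,\dots]\otimes S^\vee,\qquad P^1\iota_1=\pm p_3,\qquad P^1\iota_{b+1}=\iota_b^3. \]
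Dually, $H=\Gamma[y_1,y_2,\dots]\otimes S$. The class $a=y_1$ is invariant, and $A$ is a free module over $\F[v_3,v_4,\dots][a]/a^3$.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of $\mathrm K(\Z,3)\to\BS\to\BSO$. The cohomology of the fiber is exterior on the classes $x_b=P^{3^{b-1}}\cdots P^1x_0$ for $b\geq0$, and polynomial on the classes $Q_bx_0$ for $b\geq1$. The fundamental class $x_0$ transgresses to $\pm s_1$, so $x_b$ transgresses to $\pm s_{\ell_b}$. These are polynomial generators of $H^*\BSO$. The $Q_bx_0$ transgress to zero. Hence $E_\infty=S^\vee\otimes\F[Q_1x_0,Q_2x_0,\dots]$.

Let $\iota_1$ be the class that restricts to $Q_1x_0$, and let $\iota_{b+1}=P^{3^b}\iota_b$. These are primitive, and $\iota_b$ restricts to $\pm Q_bx_0$. We have $P^1\iota_{b+1}=P^{3^b+1}\iota_b=\iota_b^3$. In positive degrees less than $16$ the cohomology of $\BS$ is that of $\Sigma^8ko$, so $P^1\iota_1$ is a nonzero element of $H^{12}\BS=\F\{p_3\}$.

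The class $a$ is invariant because $H_4R=0$ and $P^2U=p_2U=0$. Since $A$ is free over $\F[v_3,v_4,\dots]$ with quotient $H$, and agrees with $H$ in weights less than $13$, the last claim follows.
\end{proof}

The following Hopf algebra will appear twice.

\begin{lemma}\label{block}
Let $D$ be the dual of $\F[w_1^3,w_2,w_3,\dots]$, where the $w_j$ are primitive, $P^1w_1^3=0$ and $P^1w_j=\pm w_{j-1}^3$ for $j\geq2$. Thus $D=\Gamma[y_1,y_2,\dots]/(y_1)$. For $j\geq2$ let $V_j=\F\{y_j,\gamma_3(y_{j-1})\}$. Then multiplication
\[ \bigotimes_{j\geq2}(\F\oplus V_j)\lra D \]
is an injection of $\partial$-modules with free cokernel.
\end{lemma}

\begin{proof}
As a coalgebra with an action of $P^1$, the dual of $D$ is the tensor product of the $\F[w_{j-1}^3]\{1,w_j,w_j^2\}$. Each of these is the sum of $\F$, of $\F\{w_j,w_{j-1}^3\}$, and of the free modules generated by the $w_j^2w_{j-1}^{3n}$ for $n\geq0$.
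\end{proof}

\begin{remark}\label{V}
Let $V$ be a two-dimensional $\partial$-module in weights $\ell$ and $\ell+1$, with $\partial\neq0$. It embeds in a free module with quotient $\F$ in weight $\ell+2$. The class $h\in\T^\partial(V)$ of this extension has bidegree $(1,\ell+2)$ and index $2\ell+1$. For every $M$, multiplication by $h$ is an isomorphism $\T^\partial(M)\to\T^\partial(V\otimes M)$.
\end{remark}

\section{Proof of the main theorems}

\noindent
We prove Theorem \ref{algebra} by computing $\T$ first for $H/a$, then for $A/a$, and finally for $A$.

\medskip
\noindent
Define $f_1=\rho_1^3$, and $f_b=\rho_{k_b}$ for $b\geq2$. These are among the polynomial generators of $S$. By \eqref{witt} and the relation $\rho_{3k}=\rho_k^3$, they generate an ideal closed under $\partial$. Let $\bar S=S/(f_1,f_2,\dots)$.

\begin{lemma}\label{slice}
The inclusion $\N\subset S$ induces an isomorphism $\K\otimes\N\cong\T^\partial(\bar S)$.
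\end{lemma}

\begin{proof}
Note that $\N\subset S$, because $S$ contains all cubes. The map in question is injective, since $\N\to\bar S\to O'$ is an injection of trivial $\partial$-modules. Write $[M]=\sum_\nu\dim\T^\partial_\nu(M)\,t^\nu$. We then have $[\bar S]\geq[O]$ coefficientwise, and we must show equality.

Let $\bar O=O/(\rho_{k_1},\rho_{k_2},\dots)$. The $\rho_{k_b}$ form a regular sequence, and each is killed by $\partial$ modulo the previous ones. The resulting long exact sequences give
\begin{equation}\label{upper}
[\bar O]\leq[O]\prod_{b\geq1}(1+t^{2k_b+3}).
\end{equation}

On the other hand, $\bar O$ is a free module over its subalgebra $\bar S$, as one sees on the Witt generators. The quotient $D=\bar O\otimes_{\bar S}\F$ is dual to $\F[s_{\ell_0}^3,s_{\ell_1},s_{\ell_2},\dots]$. Since $P^1s_{\ell_b}=2\ell_bs_{\ell_b+1}=\pm s_{\ell_{b-1}}^3$, Lemma \ref{block} applies to $D$. By \eqref{witt}, for $b\geq1$ we have
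\[ \partial\theta_{3\ell_{b-1}}=\pm\rho_{\ell_b},\qquad\partial\rho_{\ell_b}=0\qquad\text{in }\bar O. \]
So the submodules $W_b=\F\{\rho_{\ell_b},\theta_{3\ell_{b-1}}\}$ of $\bar O$ lift the two-dimensional submodules of $D$ in that lemma. Consider the multiplication map
\[ \bar S\otimes\bigotimes_{b\geq1}(\F\oplus W_b)\lra\bar O, \]
and filter both sides by the powers of the augmentation ideal of $\bar S$. The filtration is finite in each weight. The associated graded map is the tensor product of $\mathrm{gr}\,\bar S$ with the map of Lemma \ref{block}. Hence our map is an isomorphism on $\T^\partial$, and Remark \ref{V} gives
\[ [\bar O]=[\bar S]\prod_{b\geq1}(1+t^{2\ell_b+1}). \]
As $2\ell_b+1=2k_b+3$, this is compatible with \eqref{upper} and $[\bar S]\geq[O]$ only if $[\bar S]=[O]$.
\end{proof}

\begin{lemma}\label{Ha}
We have $\T(H/a)=\K\otimes\Lambda(h_2,h_3,\dots)\otimes\N$, where $h_b$ has bidegree $(1,\ell_b+2)$. The map to $\T^\partial(O)$ is the projection onto $\K\otimes\N$.
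\end{lemma}

\begin{proof}
The dual of $H/a$ is $\F[\iota_1^3,\iota_2,\dots]\otimes S^\vee$, and both factors are closed under $P^1$. So $H/a=D\otimes S$ as a $\partial$-algebra, where now $D$ is the algebra of Lemma \ref{block} with $w_b=\iota_b$. Put $\bar H=D\otimes\bar S$. The projection $H/a\to\bar H$ is adjoint to a map of $P$-comodule algebras
\begin{equation}\label{coind}
H/a\lra P\,\square_{P(0)}\bar H.
\end{equation}

We claim that this is an isomorphism. The target is free over $\Xi=\F[t_1^3,t_2,t_3,\dots]$ with quotient $\bar H$. The $f_b$ have the same weights as the generators of $\Xi$, so the two sides have the same Poincar\'e series. Modulo decomposables, $f_b$ maps to a multiple of the $b$th generator of $\Xi$, and it is enough to see that this multiple is nonzero. For $b=1$ it is $\pm\langle P^3U,f_1\rangle=\pm\langle p_3,c_1^3\rangle=\pm1$. For $b\geq2$, the Milnor primitive dual to $t_b$ sends $U$ to $\pm s_{k_b}U$, and $\langle s_{k_b},\rho_{k_b}\rangle=\pm k_b\neq0$. This proves the claim.

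By change of rings, $\T(H/a)=\T^\partial(D\otimes\bar S)$. Now apply Lemmas \ref{block} and \ref{slice}, taking for $h_b$ the class attached by Remark \ref{V} to $V_b=\F\{y_b,\gamma_3(y_{b-1})\}$. For the last statement, note that $\T^\partial(O)$ injects into $\T^\partial(O')$, and that $H/a\to O'$ factors through $\bar S$.
\end{proof}

We next put back $v_3,v_4,\dots$, and show that they cancel $h_3,h_4,\dots$. For $b\geq3$ let $L_b=A/(a,v_3,\dots,v_{b-1})$. It agrees with $H/a$ in weights less than $k_b$, and there are exact sequences of comodules
\begin{equation}\label{vb}
0\lra\Sigma^{4k_b}L_b\xrightarrow{\ v_b\ }L_b\lra L_{b+1}\lra0,
\end{equation}
\begin{equation}\label{four}
0\lra\Sigma^{24}L_3\xrightarrow{\ a^2\ }\Sigma^8A\xrightarrow{\ a\ }A\lra L_3\lra0.
\end{equation}
The second identifies $\Ext^{s,w}(Y_*\otimes L_3)$ with $\Ext^{s+2,w-6}(Y_*\otimes L_3)$ for $s>0$. By induction on $w$, the comodule $L_3$ is $Y$-acyclic. Hence so are all the $L_b$.

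\begin{lemma}\label{link}
For $b\geq3$, the connecting homomorphism of \eqref{vb} sends $h_b$ to $\pm\beta$.
\end{lemma}

\begin{proof}
By \eqref{coind}, the inclusion $V_b\subset\bar H$ corresponds to a comodule map from $\Sigma^{4\ell_b}BP_*\{1,t_1\}$ to $H/a$. As $\ell_b+2<k_{b+1}$, we may regard both this map and $h_b$ as having values in $L_{b+1}$. Compose the map with the surjection $d/dt_1$ from $\Sigma^{4k_b}Y_*$. Since $L_b$ is $Y$-acyclic and $Y$ is self-dual, the composite lifts to $L_b$. The lift sends $1$ to $cv_b$ for some $c\in\F$, and it sends $t_1$ to an element $y$ which reduces to $y_b$ in $\bar H$. By \eqref{beta} and naturality, the connecting homomorphism sends $h_b$ to $\pm c\beta$. We must show that $c\neq0$.

Let $r\in BP^4BP$ be the operation dual to $t_1$. It acts by derivations, and it preserves $I$. We have $ry=\pm cv_b$ in $L_b$. Choose a ring map $\mathrm{MSO}\to BP$. We write $U\in BP^0R$ for its restriction, and $\epsilon=\langle U,-\rangle:BP_*R\to BP_*$ for the associated ring homomorphism. The Cartan formula gives
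\[ \lambda(x):=\langle rU,x\rangle=r\epsilon(x)-\epsilon(rx). \]
Lift $y$ to $\tilde y\in BP_*R$. Then $\epsilon(\tilde y)\in I^2$, because $BP_*$ has no generator of weight $\ell_b$. Also $\epsilon(r\tilde y)\equiv\pm cv_b$ modulo $I^2$, because $\epsilon$ carries the weight $k_b$ part of the kernel of $BP_*R\to L_b$ into $I^2$. Therefore
\[ \lambda(\tilde y)\equiv\pm cv_b\pmod{I^2}. \]

Let $\mathfrak m$ be the maximal homogeneous ideal of $BP_*R$. The map $\lambda$ is a derivation along $\epsilon$, and it has values in $I$, since $P^1$ kills the mod $3$ Thom class. So $\lambda(\mathfrak m^2)\subset I^2$. By Lemma \ref{BString}, $\mathfrak m/\mathfrak m^2$ has rank one in weight $\ell_b$, and $\tilde y$ generates it. It therefore suffices to find any element of weight $\ell_b$ on which $\lambda$ is nonzero modulo $I^2$.

Let $\eta$ be the canonical line bundle on $\mathbb CP^\infty$, and $z$ its $BP$-Euler class. The real bundle underlying $\eta^2-4\eta+3$ has $p_1=0$, so it lifts to $\BS$. Write $rz=zg(z)$. Then $g$ is an even series congruent to $\pm z^2$ modulo $I$, and on this bundle
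\[ rU=\big(g([2]z)-4g(z)\big)U. \]
Since $[2]z\equiv-z$ and $4\equiv1$ modulo $I$, the factor in parentheses is $\pm\big(([2]z)^2-4z^2\big)$ modulo $I^2$. Modulo $I_b$ we have $[2]z=[3]z-_Fz=-z+v_bz^{3^b}+\cdots$. The coefficient of $z^{3^b+1}$ in the factor is therefore $\pm2v_b$ modulo $I^2$. This is the value of $\lambda$ on the image of the class dual to $z^{2\ell_b}U$.
\end{proof}

\begin{lemma}\label{Aa}
We have $\T(A/a)\cong\K\otimes\Lambda(h)\otimes\N$, where $h$ has index $11$, and the map to $\T^\partial(O)$ is the projection onto $\K\otimes\N$.
\end{lemma}

\begin{proof}
The connecting homomorphism of \eqref{vb} is linear over $\T(L_b)$, and it sends $h_b$ to a unit. So $\T(L_{b+1})$ is free over $\T(L_b)$ on $1$ and $h_b$. In the colimit, $\T(H/a)$ is free over $\T(L_3)$ on the products of distinct $h_b$ with $b\geq3$. Hence $\T(L_3)$ maps isomorphically to $\T(H/a)/(h_3,h_4,\dots)$. Now use Lemma \ref{Ha}, with $h=h_2$.
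\end{proof}

\begin{proof} (of Theorem \ref{algebra}).
The sequence \eqref{four} defines an operator $\chi$ on $\T(A/a)$ which lowers the index by $18$. The part of $\T(A/a)$ whose index is divisible by $18$ is $\N$. We claim that for $x\in\N$ and any partition $\mu$,
\begin{equation}\label{chi}
\langle q_\mu,\chi x\rangle=\pm\langle q_1q_\mu,x\rangle.
\end{equation}

By naturality we may compute in the corresponding sequence of $\partial$-modules with $H$ in place of $A$. Represent $x$ by an element of $H/a$ killed by $\partial$, and lift it to $\tilde x\in H$. Write $\partial\tilde x=ax'$ and $\partial^2x'=a^2x''$. Then $\chi x$ is represented by $\pm x''$. Put $\iota=\iota_1$, $e=P^1\iota=\pm p_3$, and $\omega=2\iota e^2+\iota^2P^1e$. Multiplication by $a$ is dual to $d/d\iota$, and a direct calculation gives
\[ (P^1)^2(\iota^2)=d\omega/d\iota,\qquad P^1\omega=2e^3=\pm q_1. \]
Since $q_\mu$ is killed by both $P^1$ and $d/d\iota$, the following are equal up to sign:
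\begin{gather*}
\langle q_\mu,x''\rangle,\quad\langle\iota^2q_\mu,a^2x''\rangle,\quad\langle(P^1)^2(\iota^2)q_\mu,x'\rangle,\\
\langle\omega q_\mu,ax'\rangle,\quad\langle(P^1\omega)q_\mu,\tilde x\rangle,\quad\langle q_1q_\mu,x\rangle.
\end{gather*}
This proves \eqref{chi}. It follows that $\chi:\N\to\N$ is surjective with kernel $\N'$.

Now filter $A$ by the powers of $a$. We obtain a spectral sequence converging to $\T(A)$, with
\[ E_1=\T(A/a)\otimes\F[a]/a^3,\qquad d_1=a\delta,\qquad d_2=a^2\delta'. \]
The operators $\delta$ and $\delta'$ are $\K$-linear, and lower the index by $7$ and $11$ respectively. The definition of the differentials gives $\delta'\delta=\pm\chi$ modulo the image of $\delta$. The four summands $\N$, $\alpha\N$, $h\N$, $\alpha h\N$ of $\T(A/a)$ have indices $0$, $-1$, $11$, $10$ modulo $18$. So the only possible components of these operators are
\[ \delta:\N\lra h\N,\qquad\delta':h\N\lra\N, \]
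and their multiples by $\alpha$. The composite of these two maps is $\pm\chi$, so $\delta'$ is surjective. It maps the part of $h\N$ of index $18j+11$ to the part of $\N$ of index $18j$, and these have the same finite dimension. So $\delta'$ is bijective, and $\delta$ is surjective with kernel $\N'$. It follows that $E_\infty=\K\otimes\N'\otimes\F\{1,a\}$.
\end{proof}

\noindent
We turn to the topological consequences.

\begin{proof} (of Theorem \ref{general}).
We first construct the $\kappa_\mu$. Choose generators for a free complement to $\N$ in $O$. The Atiyah--Hirzebruch spectral sequence for $(Y\wedge E)_*\BSO$ collapses. By the self-duality of $Y$, each generator is therefore the image of the top cell under a map $\Sigma^dY\to E\wedge\BSO_+$. The induced map $H_*\Sigma^dY\to O$ commutes with $\partial$, because $H^4E=0$. Let $C$ be the cofiber of the resulting map of $E$-modules
\[ E\wedge\bigvee\Sigma^dY\lra E\wedge\BSO_+. \]
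Then $\pi_*(H\F\wedge_EC)=\N$, so $C$ is built from $E$-cells in dimensions divisible by $36$. Since $\pi_{36j-1}E=0$, it is a free $E$-module. Choose $\kappa_\mu:C\to\Sigma^{36|\mu|}E$ to induce the functional $q_\mu$ on $\N$. For the empty partition we may take $\kappa_\emptyset=1$. An element of $O$ which is killed by $\partial$ lies in $\N+\partial^2O$. So the reduction of $\kappa_\mu$ agrees with $q_\mu$ on all such elements.

Consider the map induced by $\varphi$ on $\T(BP_*(-)/I_3)$. The Thom diagonal is a ring map, and it sends $a$ to $a\otimes1$, since $a$ maps to zero in $O$. So our map commutes with multiplication by $\K$ and by $a$. By Theorem \ref{algebra} and Definition \ref{admissible}(ii), each side is obtained from its part of index divisible by $18$ by tensoring with $\K\otimes\F\{1,a\}$. On that part the map is
\[ \N'\lra\bigoplus_{\mu\in\Par}\F,\qquad x\longmapsto(\langle q_\mu,x\rangle)_\mu, \]
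which is an isomorphism.

We now remove $v_2$, $v_1$ and $3$ in turn. At each stage the element in question acts invertibly on $\T$ of the mapping cone of the map of comodules. For $v_2$ and $v_1$ this forces those groups to vanish, as they are bounded below in index. For $3$ it does so because they are killed by $3$. Hence $\varphi$ is a $\T$-equivalence.

The Adams--Novikov spectral sequence for $Y\wedge X$ is concentrated on the zero line when $BP_*X$ is $Y$-acyclic. So transfers are permanent cycles, and we may divide the spectral sequence for $X$ by them. The resulting $E_2$-term is the part of $\T(BP_*X)$ with $s\geq0$. Thus $\varphi$ is an isomorphism on these quotient spectral sequences, and hence on the elements of positive filtration in homotopy. These are exactly the torsion elements, because the zero lines are torsion free.
\end{proof}

\begin{proof} (of Theorem \ref{cancel}).
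Any map from a spectrum with odd cells to a spectrum with even homotopy is null. We use this in two ways. First, suppose that $X\in\mathcal E$ has even homotopy. Then $X\to BP\wedge X$ splits, so $H^*X$ is a sum of shifted copies of $H^*BP$. Lifting generators to $BP^*X$ shows that $X$ is a $BP$-wedge. This applies to $Y\wedge X$ for every $X\in\mathcal E$, and to $X$ itself if $\T(BP_*X)=0$. Second, every map from a $BP$-wedge $W$ to $\Sigma X$, with $X\in\mathcal E$, is null. Indeed, $W$ is a retract of $W\wedge Y$, and $[W\wedge Y,\Sigma X]=[W,\Sigma^{-7}Y\wedge X]=0$.

A self-map of $\Sigma^dBP$ which is nonzero on the bottom homology class is an equivalence. So $X$ is reduced if and only if no composite $\Sigma^dBP\to X\to\Sigma^dBP$ has this property. This condition passes to wedges. Given any $X\in\mathcal E$, split off suspensions of $BP$ in order of increasing degree for as long as possible. There are finitely many in each degree, so their wedge splits off, and the complement is reduced.

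Now let $f:X\to X'$ be a $\T$-equivalence of reduced spectra, and put $W'=Y\wedge X$. The map $X\to X'\vee W'$, given by $f$ and the bottom cell of $Y$, is split injective in integral homology. Its cofiber $W$ is in $\mathcal E$ and has $\T(BP_*W)=0$. Hence $W$ is a $BP$-wedge, and the cofiber sequence splits. We obtain an equivalence $X\vee W\to X'\vee W'$ having $f$ as a component. Let $g:X'\to X$ be the corresponding component of its inverse. Then $1-gf$ and $1-fg$ factor through $BP$-wedges.

Suppose we are given maps $v:X\to W'$ and $u:W'\to X$. Since $X$ is reduced, $vu$ carries $H^*W'$ into its decomposables over the Steenrod algebra. So $vu$, and with it $uv$, is nilpotent on cohomology in each degree. It follows that $gf$ is an isomorphism on cohomology, and so is an equivalence. The same holds for $fg$.
\end{proof}

\section{Examples}

We apply Theorem \ref{general} to two admissible pairs. The first gives Theorem \ref{main1}. That theorem shows that $R$ itself may be used as the ring $E$, and this leads to the second pair and to Theorem \ref{main2}.

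\subsection{Topological modular forms}

Take $E=F=\tmf$, which is an $R$-algebra by \cite{AHR}. We use the following facts. The orientation $R\to\tmf$ is $15$-connected \cite{Hil}. The spectrum $Y\wedge\tmf$ is equivalent to $\tmf_1(2)$, a complex orientable ring spectrum with even homotopy \cite{Mat}. The stack associated to the complex bordism of $\tmf$ is the moduli stack of cubic curves \cite{Mat}. At the prime $3$ this stack is presented by the Hopf algebroid
\[ \big(\Z_{(3)}[a_2,a_4],\ \Z_{(3)}[a_2,a_4,r]/(r^3+a_2r^2+a_4r)\big) \]
of the curves $y^2=x^3+a_2x^2+a_4x$ \cite{Bau}. Here $v_1=\pm a_2$ modulo $3$, and $v_2=\pm a_4^2$ modulo $I_2$.

\medskip
\noindent
The odd homotopy of $\tmf$ lies in degrees $3$, $13$, $27$ and $37$ modulo $72$, so condition (i) of Definition \ref{admissible} holds. The comodule $BP_*\tmf$ is $Y$-acyclic, and $(3,v_1,v_2)$ is regular on it. Modulo $I_3$ the Hopf algebroid is defined over $\F[a_4]/a_4^2$. Filtering by $a_4$ gives a spectral sequence with $E_1=\Lambda(\alpha)\otimes\F[\beta]\otimes\F\{1,a_4\}$. It collapses, since $\alpha$ and $\beta$ come from the sphere and $a_4$ is invariant. By connectivity, $a$ maps to $\pm a_4$. So condition (ii) holds as well.

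\medskip
\noindent
Theorem \ref{general} now gives the isomorphism of Theorem \ref{main1}, there being no torsion at primes greater than $3$. The ranks are those of $H^*(\BS;\mathbb Q)=\mathbb Q[p_2,p_3,\dots]$. This completes the proof of Theorem \ref{main1}.

\subsection{A quotient of $\MS$}

By Theorem \ref{main1} we have $\pi_{36j-1}R=0$, so $E=R$ satisfies condition (i). The bottom classes of the spectra $\Sigma^{36|\mu|}\tmf$ are permanent cycles. The isomorphism of spectral sequences in Theorem \ref{general} therefore shows that every element of $\N'\subset\T(A)$ comes from $\pi_*R$. Choose
\[ z_m\in\pi_{36m}R,\qquad m\geq2, \]
mapping to polynomial generators of $\N'$. Let $F=R/(z_2,z_3,\dots)$ be the smash product over $R$ of the cofibers of these elements.

\medskip
\noindent
The $z_m$ form a regular sequence in $H$. Indeed, their images in $O'$ are the chosen generators of $\N'$, and $O'$ is free over $\N'$. Since $O$ is free over $\F[c_k:3\nmid k]$ with quotient $O'$, the sequence is regular in $O$. Since $O$ is free over $S$, it is regular in $S$. Finally, $H$ is free over $\Gamma[y_1,y_2,\dots]$ with quotient $S$.

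\medskip
\noindent
It follows that $F\in\mathcal E$, and that $BP_*F=BP_*R/(z_2,z_3,\dots)$ is free over $BP_*$. By Theorem \ref{algebra} the sequence is also regular on $\T(A)$, so that
\[ \T(BP_*F/I_3)=\T(A)/(z_2,z_3,\dots)=\K\otimes\F\{1,a\}. \]
Thus $(R,F)$ is an admissible pair. Write $F$ as the wedge of a reduced spectrum $\B$ and a $BP$-wedge. Theorem \ref{general} gives a $\T$-equivalence from the reduced part of $R$ to $\bigvee_{\mu\in\Par}\Sigma^{36|\mu|}\B$. It is an equivalence by Theorem \ref{cancel}. This is the splitting of Theorem \ref{main2}.

\medskip
\noindent
The group $H^8R$ is generated by $\iota_1U$, and $P^1(\iota_1U)=\pm P^3U\neq0$. So any summand of $R$ which carries the class $1$ also carries the class $a$. This has two consequences. First, if $\B=X\vee X'$ and $X$ carries $1$, then $\T(BP_*X'/I_3)=0$. Hence $\T(BP_*X')=0$, and $X'$ is a $BP$-wedge, which must be trivial. So $\B$ is indecomposable. Second, the composite $\B\to R\to\tmf$ is an isomorphism on $\T(BP_*(-)/I_3)$. As in the proof of Theorem \ref{general}, it is then an isomorphism on torsion.

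\subsection{Multiplicities}

It remains to count the cells of $\B$ and the copies of $BP$. For a graded vector space $M$, let $p(M)$ be its Poincar\'e series in a variable $x$ of weight one. Thus $p(H_*BP)=\prod_{b\geq1}(1-x^{k_b})^{-1}$. For a finite subset $J$ of $\{3,4,\dots\}$, put $n=\sum_{b\in J}(3^b+2)$ and
\[ e_J=\begin{cases}x^{n/2}&\text{if $|J|$ is even,}\\ x^{(n-1)/2}(1+x)&\text{if $|J|$ is odd.}\end{cases} \]

\begin{thm}\label{count}
The Poincar\'e series of $\B$ is
\[ p(H_*\B)=p(H_*BP)\cdot\frac{1+x^2}{1+x+x^2}\cdot\sum_Je_J, \]
and the multiplicities in Theorem \ref{main2} are determined by
\[ p(H_*BP)\sum_km_kx^k=\prod_{m\geq2}\frac1{1-x^m}-p(H_*\B)\prod_{m\geq2}\frac1{1-x^{9m}}. \]
\end{thm}

\begin{proof}
The second formula follows from the splitting. For the first, we claim that $\T(BP_*F/I_b)$ is additively
\[ \K\otimes\F\{1,a\}\otimes\Lambda(h_3,\dots,h_{b-1}), \]
with $h_i$ of index $3^i+2$. We know this for $b=3$. If it holds for $b$, then every class has index less than $3^b-1$, which is the index of $v_b$. So $v_b$ is zero in this ring, and the claim follows for $b+1$. In the colimit we obtain $\T(M)$ for $M=H_*\B$.

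Next, all transfers in $\Ext^0(M)$ are zero. A nonzero transfer would come from a homotopy class of the $BP$-wedge $\Sigma^{-8}Y\wedge\B$. That class extends over a suspension of $BP$. Composing with the projection onto the top cell of $Y$, we would get a map $\Sigma^dBP\to\B$ which is nonzero on the bottom homology class. Since $BP^*\B\to H^*\B$ is onto, this map would split, whereas $\B$ is reduced.

Put $M'=\Ext^0(Y_*\otimes M)$. As the transfers vanish, \eqref{beta} gives an exact sequence
\[ 0\lra\T^0(M)\lra M'\lra\Sigma^4M'\lra\T^1(M)\lra0. \]
Since $Y\wedge\B$ is a $BP$-wedge, $p(M')=(1+x+x^2)\,p(M)/p(H_*BP)$. Therefore
\[ (1-x^3)\,p(M)/p(H_*BP)=p(\T^0(M))-p(\T^1(M)). \]
A class of even index $\nu$ contributes $x^{\nu/2}$ to the right side, and a class of odd index contributes $-x^{(\nu+3)/2}$. So the classes $\prod_{b\in J}h_b$ and $\alpha\prod_{b\in J}h_b$ together contribute $(1-x)e_J$, and their multiples by $a$ contribute $x^2(1-x)e_J$.
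\end{proof}

\noindent
This completes the proof of Theorem \ref{main2}.

\begin{remark}
Expanding the series gives $\sum m_kx^k=x^4+x^6+x^7+x^8+x^9+3x^{10}+\cdots$. The splitting therefore begins
\[ \MS_{(3)}\simeq\B\vee\Sigma^{16}BP\vee\Sigma^{24}BP\vee\Sigma^{28}BP\vee\Sigma^{32}BP\vee\Sigma^{36}BP\vee\cdots, \]
and the second copy of $\B$ starts in dimension $72$.
\end{remark}

\end{document}
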